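# Matrix Scaling and Balancing to Entrywise Accuracy in Almost-Linear Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** The fastest known algorithms for matrix scaling and balancing make the row and column sums nearly correct. Their scaling factors can still be wrong by a factor $2^{\Omega(n)}$. We give a deterministic $m^{1+o(1)}$-time algorithm that computes every exact scaling factor, and hence every entry of the scaled matrix, to within a factor $e^{\pm\varepsilon}$. The bound holds even when the factors span an exponential range. It also yields an almost-linear-time algorithm for high-accuracy max-balancing.

## 1. Introduction

Let $G=(V,E)$ be a weakly connected directed multigraph with $n$ vertices, $m$ edges and no loops. For $e=(v,v')$ write $(Bx)_e=x_v-x_{v'}$, so that $B^\top f$ is the divergence (net outflow) of $f$. Given $a\in\mathbb R^E$ and $d\in\mathbb Z^V$, put

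$$f(x)=\exp(a+Bx),\qquad F(x)=\sum_e f_e(x)-\langle d,x\rangle .$$

We seek a minimizer $x^*$ of $F$, that is, a solution of $B^\top f(x^*)=d$. We assume that one exists. It is then unique up to an additive constant. Write $f^*=f(x^*)$ and $\operatorname{osc}(x)=\max_v x_v-\min_v x_v$.

For a nonnegative matrix $A$, taking $a_{ij}=\log A_{ij}$ gives our two problems.

* **Balancing.** The edges are the nonzero off-diagonal entries, and $d=0$.
* **$(r,c)$-scaling.** The edges go from rows to columns, and $d=(r,-c)$. Rational marginals are first multiplied by a common denominator.

In both cases $f(x)$ lists the entries of the scaled matrix. Connected components are treated separately.

### Previous results

Cohen, Mądry, Tsipras and Vladu [CMTV] make the *residual* $B^\top f(x)-d$ smaller than $\varepsilon$ in time $\widetilde O(m\log\kappa\log^2(1/\varepsilon))$, where $\kappa$ is the ratio of the extreme scaling factors. They also give a bound of $\widetilde O(m^{3/2}\log(1/\varepsilon))$. Allen-Zhu, Li, Oliveira and Wigderson [ALOW] independently obtained similar results. The best general bound is $m^{1+o(1)}$, for quasipolynomially bounded entries and $1/\varepsilon$, due to Chen, Kyng, Liu, Peng, Probst Gutenberg and Sachdeva [CKL22].

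A small residual does not determine the solution. For example, balance the matrix with $A_{i,i+1}=1$ and $A_{i+1,i}=4$ for $1\le i<n$, and $A_{n,0}=A_{0,1}=1$. Set $x_i=-i\log2$ for $i\ge1$ and $x_0=-j\log 2$. Every $j\in[n/4,3n/4]$ gives residual $2^{-\Omega(n)}$. So a residual guarantee locates $x^*$ only if $\log(1/\varepsilon)=\Omega(n)$, where none of the bounds above is almost linear.

For approximating $x^*$ itself, the best worst-case bound we know is $\widetilde O(mn)$ arithmetic operations, from general convex-cost network algorithms [KM, AHO]. The weaker goal of small relative imbalance at every vertex was studied in [ORY].

A limiting case is *max-balancing* [SS]: find $x^\circ$ such that, across every cut, the largest values of $a+Bx^\circ$ in the two directions agree. The best known bound is the exact $O(mn+n^2\log n)$ algorithm of Young, Tarjan and Orlin [YTO]. Orlin and Végh [OV] give a faster coarse approximation.

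For the linear analogue of our problem, SDDM systems, Farfan, Ghadiri and Yang [FGY] recently achieved entrywise accuracy in almost-linear time.

### New results

Let $U\ge\max\{m,\|a\|_\infty,\|d\|_1,1/\varepsilon\}$. Note that $U$ bounds only the *logarithms* of the entries.

**Theorem 1.** Suppose $\log U\le\log^{O(1)}m$. For both balancing and scaling, a deterministic algorithm computes $x$ with
$$\operatorname{osc}(x-x^*)\le\varepsilon$$
in time $m^{1+o(1)}$. In particular, $e^{-\varepsilon}f^*_e\le f_e(x)\le e^{\varepsilon}f_e^*$ for every entry $e$.

This conclusion implies the residual guarantees of [CMTV, CKL22]. In the balancing case it also balances every vertex and every cut to within a factor $e^{2\varepsilon}$.

**Corollary 2.** Under the same assumption, the max-balancing of a strongly connected graph can be computed to additive error $\varepsilon$ deterministically in time $m^{1+o(1)}$.

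One of our lemmas also improves the running time for the original residual guarantee. When $m\ge n^{3/2}$, it removes both the factor $\log\kappa$ of [CMTV] and the factor $m^{o(1)}$ of [CKL22].

**Theorem 3.** If the nonzero entries lie in $[1/U,U]$, then for both problems one can find $x$ with $\|B^\top f(x)-d\|_1\le 1/U$, with high probability, in time $(m+n^{3/2})\log^{O(1)}U$.

Times count arithmetic operations, including $\exp$, $\log$ and rounding. All stored numbers have magnitude $U^{O(1)}$, and exponentially small entries are represented only by their logarithms. The algorithms are not strongly polynomial. We assume throughout that $m$ exceeds a large constant.

### Overview

We track the magnified solution $e^sf^*$ with a barrier method as $s$ increases. When the flow on an edge becomes polynomially large, we can determine it accurately and contract the edge. Such contractions go back to [Orl, SS], and [CKL24] uses them inside an $\ell_1$ interior point method.

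The parameter $s$ may travel distance $\Omega(n)$ or more, so we cannot touch every edge at every scale. Instead we move the flow along minimum-ratio cycles, as in [CKL22], and charge all scales to one potential.

The difficulty is that large flows should grow like $e^s$ while small flows stay nearly fixed. This creates an imbalance that must be rerouted continually, and rerouting it edge by edge is too slow. Our main device is to compress the large flows into a small set of shortcuts, called *springs*, which absorb the imbalance cheaply.

## 2. Tools

We use three published tools. Write $\|\Delta\|_\ell=\sum_i\ell_i|\Delta_i|$. A circulation is a vector of divergence zero, and may have negative coordinates.

**Tool A: dynamic minimum-ratio cycles** ([CKL24, Section 3]; see also [KMPS]). Consider a graph with at most $m^{1+o(1)}$ arcs. Arc $i$ has a flow value $z_i$, a gradient $\tilde c_i$ and a length $\tilde\ell_i>0$, where $|\tilde c_i|$, $\tilde\ell_i$ and $1/\tilde\ell_i$ are quasipolynomially bounded. There is $\gamma=m^{o(1)}$ such that, for parameters $\eta,\chi\in[m^{-o(1)},1]$, a deterministic data structure supports the following operations.

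* Insert or delete an arc, update its data, or read its flow.
* **Push.** This has one of two outcomes.
  * It certifies that $|\langle\tilde c,\Delta\rangle|\le\eta\|\Delta\|_{\tilde\ell}$ for all circulations $\Delta$.
  * It adds to $z$ a circulation $\Delta$ with $\langle\tilde c,\Delta\rangle=-\eta\chi/\gamma$ and $\|\Delta\|_{\tilde\ell}\le\chi$. It then reports a set of arcs that includes every arc whose flow has changed by more than $\chi/\tilde\ell_i$ since its last update.

Initialization takes time $m^{1+o(1)}$. The amortized time and number of reported arcs per operation are $m^{o(1)}$. In this formulation we have scaled the returned cycle, whose ratio is at most $-\eta/\gamma$, to have a fixed gradient.

**Tool B: minimum-cost flow.** With $k\le U^{O(1)}$ edges and integer data bounded by $U^{O(1)}$, a minimum-cost flow can be found deterministically in time $k^{1+o(1)}\log^{O(1)}U$ [BCK]. It can also be found with high probability in time $(k+n^{3/2})\log^{O(1)}U$ [BLL].

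**Tool C: expander decomposition** ([CGL], applied repeatedly to the remaining edges). The edges of a simple undirected graph with $k\le m^2$ edges can be partitioned into subgraphs of conductance at least $\phi=m^{-o(1)}$, with each vertex in $O(\log m)$ of them. This takes deterministic time $km^{o(1)}$.

For $x\ge0$ and $y>0$ let $D(x\|y)=x\log(x/y)-x+y$. Since $D$ is jointly convex and homogeneous, it is subadditive. The inequality $\log z\le z-1$, at $z=\sqrt{y/x}$ and at $z=x/y$, gives

$$(\sqrt x-\sqrt y)^2\le D(x\|y)\le (x-y)^2/y. \tag{1}$$

Consequently

$$x\le 2D(x\|y)+2y,\qquad y\le 2D(x\|y)+2x, \tag{2}$$

$$|x-y|/\sqrt y=|\sqrt x-\sqrt y|\,\big(\sqrt{x/y}+1\big)\le D(x\|y)+x/y+1. \tag{3}$$

Finally, define $\mathcal E(f)=\sum_e f_e(\log f_e-1-a_e)$. On nonnegative flows of divergence $d$, it differs from $\sum_eD(f_e\|f_e^*)$ by a constant.

## 3. Two static lemmas

The first lemma gives *additive* accuracy in the flow. It uses piecewise-linear approximation in the tradition of [HS], with geometrically spaced breakpoints.

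**Lemma 4.** Consider any graph with $k$ edges and integer demands $d$. Let $\hat f$ minimize $\mathcal E$ over $\{f\ge0:B^\top f=d\}$, and let $Y\ge\max\{2,k,\|a\|_\infty,\|\hat f\|_\infty\}$ be an integer. Then $\hat f$ can be computed to $\ell_\infty$-error $1/Y$ using $O(\log Y)$ minimum-cost flows. Each has the same vertices, $O(k\log Y)$ edges, and integer data bounded by $Y^{O(1)}$.

*Proof.* Let $\iota=Y^{-C}$ for a large constant $C$. A *grid flow* is a feasible flow with values in $\iota\mathbb Z\cap[0,Y]$. By flow integrality, $\hat f$ can be rounded to a grid flow with each coordinate changing by at most $\iota$. So the best grid flow has value at most $\mathcal E(\hat f)+O(kY\sqrt\iota)$. One flow computation finds an initial grid flow.

Given a grid flow $f$, let $\varphi_e(z)$ be the change in the $e$-th term of $\mathcal E$ when $f_e$ changes by $z\in[-f_e,Y-f_e]$. Let $\hat\varphi_e\ge\varphi_e$ be its linear interpolation at $0$, the two endpoints, and the points $\pm2^i\iota$ with $i\ge0$.

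For each nonzero grid value $z$ there is a breakpoint $z'$ between $z/2$ and $z$. Convexity and $\varphi_e(0)=0$ give

$$\frac{\hat\varphi_e(z/2)}{|z/2|}\le\frac{\hat\varphi_e(z')}{|z'|}=\frac{\varphi_e(z')}{|z'|}\le\frac{\varphi_e(z)}{|z|}.$$

Thus $\hat\varphi_e(z/2)\le\varphi_e(z)/2$. Minimizing $\sum_e\hat\varphi_e$ over circulations therefore halves the gap to the best grid flow. This is a minimum-cost flow problem, and it has an optimum on the grid. Rounding its slopes to multiples of $\iota$ adds error $O(kY\iota)$.

After $O(\log Y)$ iterations, $\mathcal E(f)-\mathcal E(\hat f)=O(kY\sqrt\iota)$. The claim follows because $\mathcal E$ is $(1/Y)$-strongly convex on $[0,Y]^k$. ∎

**Proof of Theorem 3.** For balancing, $f_e^*\le F(0)\le U^2$. For scaling, $f_e^*\le U$. Lemma 4 and Tool B give $\tilde f$ within $\iota=U^{-3}$ of $f^*$ in the claimed time. Parallel edges can be avoided by taking $O(\log U)$ copies of each vertex, joined by edges of cost zero.

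Now require $f_e(x)\le\tilde f_e+2\iota$ for all $e$, and $f_e(x)\ge\tilde f_e-2\iota$ whenever $\tilde f_e\ge3\iota$. After taking logarithms, these are difference constraints that $x^*$ satisfies with slack $U^{-O(1)}$. They remain feasible when rounded inward to a grid of spacing $U^{-O(1)}$. One near-linear-time negative-weight shortest path computation [BNW] solves them. The solution has $\|f(x)-f^*\|_\infty\le4\iota$, so its residual is at most $8m\iota\le 1/U$. ∎

To *pin* a forest $\mathcal T$ at positive values $\tilde f_e$ is to impose $f_e(x)=\tilde f_e$ for $e\in\mathcal T$. This fixes the differences of $x$ within each tree. We contract each tree, add up its demands, absorb the fixed offsets into $a$, and delete loops. The result is an instance of the same form. It has a minimizer, since $F$ has bounded level sets modulo constants.

**Lemma 5.** If $x'$ is the minimizer after pinning, then
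$$\operatorname{osc}(x'-x^*)\le\sum_{e\in\mathcal T}|\log(\tilde f_e/f_e^*)|.$$

*Proof.* Put $z=x'-x^*$. The values of $z$ at the ends of $e\in\mathcal T$ span an interval of length $|\log(\tilde f_e/f_e^*)|$. It suffices to show that these intervals cover $(\min z,\max z)$.

Suppose a point $\vartheta$ is uncovered. Then $S=\{v:z_v>\vartheta\}$ is a union of trees, counting isolated vertices as trees. By optimality, both $f(x')$ and $f^*$ have net outflow $d(S)$ from $S$. But $f(x')$ is strictly larger than $f^*$ on edges leaving $S$, and strictly smaller on edges entering $S$. This contradicts connectivity. ∎

Thus the errors of successive pinnings add and are never amplified.

**Reduction of scaling to balancing.** Use Lemma 4 to find $\tilde f$ within $U^{-10}$ of $f^*$. Pin a spanning forest of $\{e:\tilde f_e\ge1/(4m)\}$ at the values $\tilde f_e$. By Lemma 5 the error is $O(U^{-8})$.

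Every surviving edge has $f_e^*\le1/(2m)$. The demand of each contracted vertex is therefore an integer of absolute value at most $1/2$, so it is zero. We obtain a solvable balancing instance with $\|a\|_\infty\le U^{O(1)}$.

After enlarging $U$ polynomially, it suffices to solve balancing to error $O(U^{-6})$. From now on $d=0$, and $G$ is strongly connected.

## 4. Compressing a flow

The next lemma replaces a flow by shortcuts whose total flow and total length are both small.

**Lemma 6.** There is $\Gamma=m^{o(1)}$ with the following property. Let $\bar g\le U^{O(1)}$ be a positive integer flow on a multigraph $H$ with $k\le m$ edges, and let $p$ be its divergence. In time $\Gamma k$ one can construct a multigraph $J$ on $V(H)$ and some new vertices, a positive integer flow $\sigma$ on $J$, numbers $h_j\ge1$, and a linear map $P:\mathbb R^J\to\mathbb R^H$ such that:

1. The flow $\sigma$ has divergence $p$ on $V(H)$ and zero on new vertices.
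2. There are probability vectors $\mu_v$ on $V(H)$, with $\mu_v=\mathbf 1_v$ for $v\in V(H)$, such that the column of $P$ for $j=(v,v')$ has divergence $\mu_v-\mu_{v'}$.
3. $\sum_j|P_{ej}|\sigma_j\le\Gamma\bar g_e$ for every $e$, and $\sum_e|P_{ej}|\le h_j$ for every $j$.
4. $\sum_jh_j\le\Gamma k$ and $\sum_j\sigma_j\le\Gamma\|p\|_1$.

Both $P$ and $P^\top$ can be applied in time $\Gamma k$.

*Proof.* We work in levels, with an integer parameter $\lambda=m^{o(1)}$ chosen below. A level receives an integer flow with $k'$ edges and divergence $p'$.

*Shortcuts.* Cancel directed cycles using dynamic trees [ST], so that the flow is acyclic. At each vertex, number the incoming units of flow edge by edge, and likewise the outgoing units. Match equal numbers. This decomposes the flow into $\|p'\|_1/2$ unit paths.

Lay all units on a line, edge by edge. The successor map is injective. There is a partition into $O(k')$ intervals, each within one edge, on which it is either undefined or a translation into a single edge. By injectivity, each interval boundary pulls back to at most one new boundary. After $\lambda$ pullbacks we have $O(\lambda k')$ intervals, on each of which the next $\lambda$ edges of the path are constant.

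Hence the unit paths have only $O(\lambda k')$ distinct subpaths with $\lambda$ edges. Greedy hitting set finds a set $C$ of $O(k'\log m/\lambda)$ vertices containing one of the $\lambda$ distinct edge heads of each such subpath.

Cut the unit paths at all vertices of $C$. Each piece has at most $\lambda$ edges. Replace identical pieces by one shortcut edge whose flow is their multiplicity, and map that edge to the piece. There are $O(\lambda k')$ shortcuts. Working with intervals, all of this takes time $k'(\lambda\log U)^{O(1)}$.

Shortcuts with both ends in $C$ form the *core*. Put all the others into $J$. These are first or last pieces of unit paths, so their total flow is at most $\|p'\|_1$. The core pieces of each unit path are consecutive, so the divergence of the core also has $\ell_1$-norm at most $\|p'\|_1$.

*Stars.* Merge parallel core edges, mapping a merged edge to the flow-weighted average of its constituents. Split the flow by binary digits into $O(\log U)$ simple graphs, each with a uniform flow value $2^i$. Apply Tool C to each, ignoring directions.

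Replace each resulting expander $X$ by a star with a new center $o$. The edge between $v$ and $o$ carries the net outflow of $v$ in $X$, and is oriented so that its flow is positive. Edges of flow zero are omitted. This preserves divergence, and the edge at $v$ carries at most $2^i\deg_X(v)$.

Map a unit flow from $v$ to $o$ to the flow of $\varrho=O(\phi^{-2}\log m)$ steps of the lazy random walk from $v$ in $X$. The walk ends within $m^{-10}$ of the stationary distribution in $\ell_1$. Route this discrepancy along a fixed spanning tree, so that $o$ corresponds exactly to the stationary distribution.

The resulting flow has $\ell_1$-norm at most $\varrho+1$. A walk started from the degree vector sends $1/2$ across each edge in each direction per step. So the whole star puts absolute load at most $(\varrho+1)2^i$ on each edge of $X$. This map and its transpose can be applied using $\varrho$ walk steps and one tree traversal.

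The stars are the input to the next level.

*Parameters.* Choose $\alpha=m^{o(1)}$, independently of $\lambda$, so that $\alpha\ge\varrho+1$ and the stars have at most $\alpha k'/\lambda$ edges. Set $\lambda=\lceil\alpha\exp\sqrt{\log m\log\alpha}\,\rceil$. There are $I\le1+\sqrt{\log m/\log\alpha}$ levels, and both $\lambda$ and $\alpha^I$ are $m^{o(1)}$.

Level $i\ge0$ has at most $k(\alpha/\lambda)^i$ edges. Under the composed maps, each becomes a flow in $H$ of $\ell_1$-norm at most $(\alpha\lambda)^i$, and their total absolute load is at most $\alpha^i\bar g$. Give the edges that this level puts into $J$ the value $h_j=\lambda(\alpha\lambda)^i$. They contribute $O(\lambda^2\alpha^{2i}k)$ to $\sum h_j$, at most $\|p\|_1$ to $\sum\sigma_j$, and load at most $\alpha^i\bar g$.

Summing over levels proves items 3 and 4 and the time bounds. Items 1 and 2 hold by construction, with $\mu_v$ obtained by composing the stationary distributions. ∎

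## 5. The balancing algorithm

### 5.1 Potential and initialization

We have $f_e^*\le F(0)\le me^U$. Also, $\log f^*$ and $a$ have the same sum around every directed cycle. Hence $|\log f_e^*|\le\Lambda:=n(2U+\log m)$.

Let $C_0$ be a large constant, and set

$$Z=C_0\gamma^2\Gamma\log U,\quad K=Z^4,\quad t=Z^{-3},\quad Q=U^2,\quad T=U^{10},\quad \delta=\frac1{3m\Lambda}.$$

Note that $Z=m^{o(1)}$. We use the barrier

$$b(u)=-\log u+\delta/u,\qquad \beta(u)=-b'(u)=1/u+\delta/u^2.$$

The algorithm maintains a time $s$ and a positive circulation $g$ on the current contracted graph. Let $g^*=g^*(s)=e^sf^*$, where $f^*$ is the optimum of the current instance. The potential, used only in the analysis, is

$$\Psi=\sum_e\big[D(g_e\|g_e^*)+b(g_e)\big].$$

Using an in-tree and an out-tree at a common root, compute a circulation with values in $[1,3m]$ and multiply it by $\delta$. Start with this $g$ at time $s=-\Lambda$. Then $\delta\le g_e\le1/\Lambda$ and $e^{-2\Lambda}\le g_e^*\le1$, so initially $\Psi=O(m\log U)$.

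### 5.2 The model for one round

Time is divided into rounds $[s_0,s_0+t]$. At the start of a round, the edges are partitioned into *heavy* edges $H$, with $g_e\ge K/2$, and *light* edges $L$, with $g_e\le2K$. Section 5.3 specifies the partition.

Put $k=|H|$ and $\bar g=\lfloor g_H\rfloor$, and apply Lemma 6. The edges of $J$ are the *springs*. During the round, write

$$\theta=e^{s-s_0},\qquad \tau=\theta-1\le2t,\qquad \rho=\tfrac14+2\tau,\qquad q_j=2\Gamma h_j/\sigma_j .$$

Tool A stores a circulation $z=(g_L,\xi,w)$ on the arcs $L\cup H\cup J$. Initially $\xi=g_H-\bar g$ and $w=\sigma$. It represents the following flow on $H$:

$$g_H=\theta\bar g+\xi+P\zeta,\qquad\text{where }\zeta=w-\theta\sigma. \tag{4}$$

The flow $\zeta$ has zero divergence at the new vertices, so $P\zeta$ and $\zeta$ have the same divergence. Since $\sigma$ and $\bar g$ also have the same divergence, $g$ is a circulation.

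The *barrier arguments* are $g_e$ for $e\in L$, together with

$$u_e=\rho\bar g_e+\xi_e\quad(e\in H),\qquad u_j^\pm=(t+\tau)\sigma_j\pm\zeta_j\quad(j\in J).$$

They will remain positive. Put $r_e=\log(\bar g_e/g_e^*(s_0))$. During the round we replace $\Psi$ by

$$
\begin{aligned}
\widehat\Psi(z,s)={}&\sum_{e\in L}\big[D(g_e\|g_e^*)+b(g_e)\big]\\
&+\sum_{e\in H}\big[r_eg_e+g_e^*-\theta\bar g_e+D(u_e\|\rho\bar g_e)+b(u_e)\big]\\
&+\sum_{j\in J}\big[q_j\zeta_j^2+b(u_j^+)+b(u_j^-)\big].
\end{aligned}
$$

Let $y_e=\log\bar g_e-a_e-s_0$ for $e\in H$. Give each arc a gradient $c$, a length $\ell$ and a rate $\omega$ as follows.

| Arc | $c$ | $\ell$ | $\omega$ |
|---|---|---|---|
| $e\in L$ | $\log g_e-a_e-s-\beta(g_e)$ | $g_e^{-1/2}+\beta(g_e)$ | $1/\ell_e$ |
| $e\in H$ | $y_e+\log\frac{u_e}{\rho\bar g_e}-\beta(u_e)$ | $u_e^{-1/2}+\beta(u_e)$ | $1+\lvert\xi_e\rvert u_e^{-1/2}+\bar g_e\beta(u_e)$ |
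| $j\in J$ | $(P^\top y)_j+2q_j\zeta_j-\beta(u_j^+)+\beta(u_j^-)$ | $\sqrt{q_j}+\beta(u_j^+)+\beta(u_j^-)$ | $\sigma_j\ell_j$ |

These quantities are computable without $x^*$. Within the round, each depends only on $s$ and that arc's coordinate of $z$.

Extend $x^*$ to new vertices by $x_v^*=\langle\mu_v,x^*\rangle$. By Lemma 6(2), $c-\nabla_z\widehat\Psi$ is the vector of potential differences of $x^*$. Hence

$$\langle c,\Delta\rangle=\langle\nabla_z\widehat\Psi,\Delta\rangle\quad\text{for every circulation }\Delta. \tag{5}$$

### 5.3 Executing a round

We run Tool A with a small constant $\eta$ and with $\chi=\Theta(1/\gamma)$, both fixed in Section 6.3. To *refresh* an arc is to store its current $c,\ell$ as $\tilde c,\tilde\ell$ and to reset its timer to expire after time $\chi/\omega$. Between rounds all edges are stored as light edges, and their timers carry over.

A round has four steps.

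1. Let $H$ consist of the edges whose flow at their last refresh was at least $K$. Build the model and refresh the arcs of $H\cup J$.
2. Call Push, refreshing every reported arc, until it returns a certificate. Then advance $s$, with $z$ fixed, until a timer expires, and refresh that arc. Repeat this step, stopping when $s=s_0+t$.
3. Compute $g_H$ from (4), delete the springs, and refresh the edges of $H$ as light edges.
4. Let $H'$ consist of the edges whose flow at their last refresh is now at least $K$, and read their flows. If some flow exceeds $T$, do the following.
   * Let $\hat g$ minimize $\mathcal E$, with $a_e+s$ in place of $a_e$, over nonnegative circulations supported on $H'$.
   * Use Lemma 4 to find $\tilde g$ within $1$ of $\hat g$.
   * Pin a spanning forest of $\{e:g_e>T\}$ at the values $e^{-s}\tilde g_e$.

Contraction keeps $g$ a circulation. When two vertices merge, we shift the offsets of the one containing fewer original vertices, and reinsert and refresh its edges. This takes $O(m\log n)$ operations in total.

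A round is *idle* if $H$ is empty, no timer expires, and the previous certificate is still current. Idle rounds require no action, and we skip them using a priority queue of timers. When one vertex remains, we output the accumulated offsets $x$.

## 6. Analysis

We will show inductively that every round starts with

$$g_e\le T,\qquad g_e^*\le4T\qquad\text{for all }e. \tag{I}$$

This holds initially. It implies that $g^*\le8T$ throughout the round.

### 6.1 Properties of the model

**Lemma 7 (stability).** There is an absolute constant $C_2$ such that the following holds for $\chi\le1/C_2$. Suppose that since an arc's last refresh, its coordinate of $z$ has changed by at most $2\chi/\tilde\ell$ and time has advanced by at most $\chi/\tilde\omega$. Then its barrier arguments, $\ell$ and $\omega$ are within a factor $2$ of their values at that refresh, and $|c-\tilde c|\le C_2\chi\tilde\ell$.

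*Proof.* Each barrier argument $u$ of the arc has $|\partial u/\partial z_i|=1$ and $\tilde\ell\ge1/\tilde u$. Its time derivative is $0$, $2\theta\bar g_e$ or $2\theta\sigma_j$, which is at most $4\tilde\omega\tilde u$. Thus $|u-\tilde u|\le6\chi\tilde u$.

This gives the claims about $\ell$ and $\omega$, using also $|\xi_e-\tilde\xi_e|\le2\chi\sqrt{\tilde u_e}$ for a heavy arc. It also shows that the $\beta$-terms of $c$ change by $O(\chi\tilde\ell)$.

The remaining terms of $c$ have the following derivatives with respect to $(z_i,s)$, for light arcs, heavy arcs and springs respectively:

$$\Big(\frac1{g_e},\,-1\Big),\qquad\Big(\frac1{u_e},\,-\frac{2\theta\xi_e}{\rho u_e}\Big),\qquad\big(2q_j,\,-2q_j\theta\sigma_j\big).$$

Each pair is $(O(\ell^2),O(\omega\ell))$, so these terms also change by $O(\chi\tilde\ell)$. ∎

The refresh rules keep the hypothesis of Lemma 7 true at all times, including along each push. In particular, the partition in step 1 meets the requirements of Section 5.2, and $H'$ contains every edge with $g_e>2K$.

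**Lemma 8 (comparison).** Assume (I).

1. Passing from $\Psi$ to $\widehat\Psi$ at the start of a round, or back at its end, raises the potential by $O(\Gamma k\log U)$.
2. Both potentials are at least $-O(\Gamma m\log U)$. If the current potential is at most $Q$, then $D(g_e\|g_e^*)\le4Q$ for all $e$, and all barrier arguments lie in $[U^{-O(1)},U^{O(1)}]$.

*Proof.* For a heavy edge we have the identity

$$D(g_e\|g_e^*)=r_eg_e+g_e^*-\theta\bar g_e+D(g_e\|\theta\bar g_e).$$

At the start of the round, $0\le\xi_e<1$ and $\zeta=0$. Each heavy edge therefore adds $O(1)$ to $\widehat\Psi-\Psi$. Each of the at most $\Gamma k$ springs adds $2b(t\sigma_j)\le O(\log U)$.

At any later time, $|\zeta_j|<3t\sigma_j$, so $|(P\zeta)_e|\le3t\Gamma\bar g_e\le\bar g_e/2$. Since $\theta-\rho\ge1/2$,

$$g_e-u_e=(\theta-\rho)\bar g_e+(P\zeta)_e\ge0 .$$

Subadditivity and (1) give

$$D(g_e\|\theta\bar g_e)\le D(u_e\|\rho\bar g_e)+2(P\zeta)_e^2/\bar g_e .$$

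By Cauchy–Schwarz and Lemma 6(3),

$$\sum_e\frac{2(P\zeta)_e^2}{\bar g_e}\le\sum_e\frac2{\bar g_e}\Big(\sum_j|P_{ej}|\sigma_j\Big)\Big(\sum_j|P_{ej}|\frac{\zeta_j^2}{\sigma_j}\Big)\le\sum_jq_j\zeta_j^2 .$$

Therefore, with $u$ ranging over all barrier arguments,

$$\widehat\Psi\ge\sum_eD(g_e\|g_e^*)+\sum_ub(u). \tag{6}$$

Now $b(u_e)\ge b(g_e)$, and $b(u_j^\pm)\ge-\log\sigma_j\ge-O(\log U)$. This proves item 1.

For item 2, note that $\frac12D(g_e\|g_e^*)-\log g_e\ge-\log(32T)$. This is clear if $g_e\le32T$. Otherwise (2) gives $D(g_e\|g_e^*)\ge g_e/4$, which suffices. So (6) implies

$$\widehat\Psi\ge\tfrac12\sum_eD(g_e\|g_e^*)+\sum_u\delta/u-O(\Gamma m\log U).$$

The same holds for $\Psi$, which is the case $H=\emptyset$. The claimed bounds follow, with (2) supplying the upper bound on $g_e$. ∎

### 6.2 The main estimate

Consider the vector

$$\Delta^*=\big(g_L^*,\ g_H^*-\theta\bar g,\ \theta\sigma\big).$$

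It is a circulation, because $\bar g$ and $\sigma$ have the same divergence. Put $\hat u_e=\theta u_e/\rho\in[u_e,8u_e]$, and define

$$
\begin{aligned}
R_e&=D(g_e^*\|g_e)+g_e^*\beta(g_e) &&(e\in L),\\
R_e&=D(g_e^*\|\hat u_e)+D(\theta\bar g_e\|\hat u_e)+(g_e^*+\theta\bar g_e)\beta(u_e) &&(e\in H),\\
R_j&=\theta\sigma_j\big(\beta(u_j^+)+\beta(u_j^-)\big) &&(j\in J).
\end{aligned}
$$

Let $R\ge0$ be the sum of all these terms.

**Lemma 9.** $\partial_s\widehat\Psi+\langle c,\Delta^*\rangle=-R$.

*Proof.* By (5), the left side is the derivative of $\widehat\Psi$ along the motion $\dot s=1$, $\dot z=\Delta^*$. Along this motion,

$$\dot g=g^*,\qquad\dot g^*=g^*,\qquad\dot\zeta=0,\qquad\dot\rho=2\theta,\qquad\dot u_e=g_e^*+\theta\bar g_e,\qquad\dot u_j^\pm=\theta\sigma_j.$$

The barriers give the $\beta$-terms of $-R$. For a light edge, $D(g_e\|g_e^*)$ has derivative
$$g_e^*\log(g_e/g_e^*)+g_e^*-g_e=-D(g_e^*\|g_e).$$

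For a heavy edge, we have $r_e=\log(\theta\bar g_e/g_e^*)$ and $u_e/(\rho\bar g_e)=\hat u_e/(\theta\bar g_e)$. Its non-barrier terms have derivative

$$g_e^*\log\frac{\theta\bar g_e}{g_e^*}+g_e^*-\theta\bar g_e+(g_e^*+\theta\bar g_e)\log\frac{\hat u_e}{\theta\bar g_e}+2(\theta\bar g_e-\hat u_e).$$

This equals $-D(g_e^*\|\hat u_e)-D(\theta\bar g_e\|\hat u_e)$. ∎

Let $\nu_e=\min\{1,g_e^*\}$ and $\nu=\sum_e\nu_e$. Let $N$ be the number of pushes that have changed $z$ so far in the current round.

**Lemma 10.** For an absolute constant $C_1$, at every time in the round,

$$Kk+\|\Delta^*\|_\ell+\sum_i\omega_i\le C_1W,\qquad\text{where }W=R+K\nu+\sqrt K\,N .$$

*Proof.* **Light edges.** Let $g_e^0\le2K$ be the flow at the start of the round, and put $M_e=|\sqrt{g_e}-\sqrt{g_e^0}|$. Since $\ell_e\ge g_e^{-1/2}$, a push changes $\sum_LM_e$ by at most $2\chi\le1$. Hence $\sum_LM_e\le N$.

By (2), $g_e\le2R_e+2g_e^*$. Considering the cases $g_e^*\ge1$ and $g_e^*<1$ gives

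$$\min\{g_e,2K\}\le2R_e+2K\nu_e. \tag{7}$$

Next,

$$\omega_e\le\min\{g_e,\sqrt{g_e}\}\le\min\{g_e,2K\}+M_e .$$

If $g_e\le1$, then $g_e^*/\sqrt{g_e}\le R_e$. If $g_e>1$, then (3) gives $g_e^*/\sqrt{g_e}\le R_e+2\sqrt{g_e}$. In both cases

$$|\Delta_e^*|\ell_e\le2R_e+2\min\{g_e,\sqrt{g_e}\}.$$

So the light edges contribute $O(W)$.

We also have

$$g_e^0\le4\min\{g_e,2K\}+2\sqrt{2K}\,M_e .$$

Indeed, the first term suffices if $g_e\ge g_e^0/4$, and otherwise $M_e\ge\frac12\sqrt{g_e^0}$. Together with (7), this gives

$$\sum_{e\in L}g_e^0=O(W). \tag{8}$$

**Heavy edges.** Applying (2) twice gives $K/4\le\theta\bar g_e\le4R_e+4g_e^*$. Hence $K\le16R_e+K\nu_e$, and so $Kk=O(W)$.

By (3), both $|g_e^*-\hat u_e|/\sqrt{u_e}$ and $|\theta\bar g_e-\hat u_e|/\sqrt{u_e}$ are $O(R_e+1)$. Moreover $\xi_e=(\rho/\theta)(\hat u_e-\theta\bar g_e)$. It follows that $|\Delta_e^*|\ell_e+\omega_e=O(R_e+1)$, so the heavy edges contribute $O(W)$.

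**Springs.** We have $|\Delta_j^*|\ell_j+\omega_j\le2R_j+3\sigma_j\sqrt{q_j}$. Cauchy–Schwarz and Lemma 6(4) give

$$\sum_j\sigma_j\sqrt{q_j}=\sum_j\sqrt{2\Gamma h_j\sigma_j}\le\sqrt{2\Gamma^3k\|p\|_1}\le Kk+\|p\|_1 .$$

The flow at the start of the round was a circulation, so $\|p\|_1\le2\sum_Lg_e^0+2k$. This is $O(W)$ by (8). ∎

### 6.3 Progress in a round

Set $\eta=1/(6C_1)$ and $\chi=\eta/(2C_2\gamma)$. By (5) and Lemma 7, each push that changes $z$ lowers $\widehat\Psi$ by at least

$$\eta\chi/\gamma-C_2\chi^2=c_0/\gamma^2,\qquad c_0=\eta^2/(4C_2).$$

Time advances only while a certificate is in force. By Lemma 7, we then have $|\langle c,\Delta^*\rangle|\le3\eta\|\Delta^*\|_\ell$. Lemmas 9 and 10 give

$$\partial_s\widehat\Psi\le-R+W/2. \tag{9}$$

Since $tK=Z$, the cost of the two changes of potential in Lemma 8 is

$$O(\Gamma k\log U)\le O(1/C_0)\int_{s_0}^{s_0+t}Kk\,ds\le\frac14\int_{s_0}^{s_0+t}W\,ds$$

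when $C_0$ is large. Also $t\sqrt K=1/Z\le c_0/(2\gamma^2)$. So if the round has $N$ pushes in total, steps 1–3 satisfy

$$\Psi_{\rm end}-\Psi_{\rm start}\le-\frac14\int R\,ds+K\int\nu\,ds-\frac{c_0}{2\gamma^2}N. \tag{10}$$

For an unfinished round, (9) gives the same bound for $\widehat\Psi$, with an extra $O(\Gamma m\log U)$ for the initial change of potential.

### 6.4 Pinning

**Lemma 11.** Suppose a round starts with (I) and reaches step 4 with $\Psi\le Q$. Then:

* Each pinned value has logarithmic error $O(U^{-7})$.
* Step 4 raises $\Psi$ by $O(\log U)$ per deleted edge.
* The next round starts with (I).

*Proof.* Lemma 8 and (2) give

$$g_e^*\le2g_e+8Q,\qquad g_e\le2g_e^*+8Q. \tag{11}$$

In particular, $g_e^*\le9Q$ outside $H'$.

The flow $\hat g$ minimizes $\sum_eD(\cdot\|g_e^*)$ among nonnegative circulations supported on $H'$. Decompose $\hat g-g^*$ into cycles that agree with it in sign. No such cycle lies inside $H'$, because subtracting it from $\hat g$ would move its coordinates toward $g^*$ and lower the objective. So every cycle uses an edge outside $H'$, and

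$$\|\hat g-g^*\|_\infty\le\sum_{e\notin H'}g_e^*\le9U^3 .$$

Thus Lemma 4 applies with $Y=U^{O(1)}$. By (11), a pinned edge has $g_e^*\ge T/3$, so $|\log(\tilde g_e/g_e^*)|=O(U^{-7})$.

By Lemma 5, pinning multiplies each $g_e^*$ by $e^{\psi_e}$, where $\psi=B(x'-x^*)$ and $\|\psi\|_\infty=O(U^{-6})$. Both $g$ and $g^*$ are circulations, so they are orthogonal to $\psi$. Before loops are deleted, $\Psi$ therefore changes by

$$\sum_eg_e^*(e^{\psi_e}-1-\psi_e)=O(mTU^{-12})\le1 .$$

Deleting a loop $e$ raises $\Psi$ by at most $\log g_e\le O(\log U)$.

Every edge with $g_e>T$ is deleted. By (11), each remaining edge has $g_e^*\le3T$ before pinning, and hence $g_e^*\le4T$ afterwards. ∎

### 6.5 Proof of Theorem 1

We argue by induction over the execution. Suppose that all rounds so far started with (I), and that Lemma 11 applied to all pinnings so far.

Fewer than $n$ edges are pinned in total. By Lemmas 5 and 11, the optimum has moved by $O(U^{-6})$ in oscillation. So $g_e^*(s)$ is always within a factor $2$ of $e^s$ times the original $f_e^*$. An edge is present only while $g_e^*\le8T$, and therefore

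$$\int\nu_e\,ds=O(\log U)\quad\text{for each edge }e .$$

Sum (10) over the rounds. Add the initial potential, the cost of pinning and the bound for the current unfinished round. At every moment,

$$\text{current potential}+\frac14\int R\,ds+\frac{c_0}{2\gamma^2}N_{\rm total}=O(Km\log U). \tag{12}$$

The right side is less than $Q$. So Lemma 11 applies again, and the induction continues. Lemma 8 shows that the data passed to Tool A stay in range. The offsets, and hence the shifted values $a_e$, also stay bounded by $U^{O(1)}$.

**Correctness.** By time $\Lambda+\log(16T)+1$, any remaining edge would have $g_e^*>8T$. So the graph has been contracted to one vertex by then. The output satisfies $\operatorname{osc}(x-x^*)=O(U^{-6})$.

**Running time.** By (12) and the lower bound in Lemma 8, both $N_{\rm total}$ and $\int R\,ds$ are at most $m^{1+o(1)}$. Hence $\int W\,ds\le m^{1+o(1)}$. The remaining work is bounded as follows.

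* Tool A reports $m^{1+o(1)}$ arcs.
* By Lemma 7, an expired timer accounts for at least $\chi/2$ of $\int\omega_i\,ds$. By Lemma 10, there are $m^{1+o(1)}$ expirations.
* Lemma 10 gives $\sum_{\rm rounds}k\le C_1Z^{-1}\int W\,ds$. So building and removing the models takes time $m^{1+o(1)}$.
* Each edge of $H'$ was heavy or was refreshed during the round. So the calls to Lemma 4 take total time $m^{1+o(1)}$.
* Each certificate and each non-idle round can be charged to a refresh or a deletion.

The total time is $m^{1+o(1)}$. With the reduction in Section 3, this proves Theorem 1. ∎

## 7. Max-balancing

**Proof of Corollary 2.** Let $M=\lceil n(\log m+2)/\varepsilon\rceil$. Apply Theorem 1 to the log-weights $Ma$ with accuracy $1$, and let $x$ be its output divided by $M$.

An exactly balanced flow crosses every cut equally in the two directions. So its largest entries in the two directions are within a factor $m$. Hence, across every cut, the two maxima of $a+Bx$ differ by at most $(\log m+2)/M\le\varepsilon/n$.

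Let $x^\circ$ be the exact max-balancing, which exists by [SS]. Suppose two consecutive values of $x-x^\circ$ differ by $\vartheta$, and let $S$ be the set of vertices above this gap. Passing from $x^\circ$ to $x$ raises every edge leaving $S$ by at least $\vartheta$, and lowers every edge entering $S$ by at least $\vartheta$. Thus $2\vartheta\le\varepsilon/n$. Summing over the gaps gives $\operatorname{osc}(x-x^\circ)\le\varepsilon$. ∎
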